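\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\D{\Delta}
\def\l{\lambda}
\def\th{\theta}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\ca{\mathcal A}
\def\co{\mathcal O}
\def\fh{\mathfrak h}
\def\fm{\mathfrak m}
\def\tW{\tilde W}
\def\bH{\bar H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\begin{document}
\title[Cocenters of double affine Hecke algebras]{Cocenters of double affine Hecke algebras and $p$-adic loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be the Bernstein--Lusztig algebra of an affine Kac--Moody root datum, with central element $q$. Its part of level zero is a double affine Hecke algebra, and its parts of positive level come from the Iwahori--Hecke algebra of a $p$-adic loop group. After inverting the elements $1-q^n$, we prove that the cocenter of $H$ is free of finite rank at each level, with a basis given by minimal length elements of Levi subgroups. There is no restriction on the invertible Hecke parameters or on the characteristic. We deduce a density theorem for $p$-adic loop groups and, for generic central character, a trace Paley--Wiener theorem.
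\end{abstract}

\maketitle

\section*{Introduction}

\subsection{} The characters of an algebra $H$ are linear forms on its cocenter $\bH=H/[H,H]$. For a finite Hecke algebra, $\bH$ has a basis with one minimal length element from each conjugacy class of the Weyl group \cite{GP}. He and Nie \cite{HN} proved this for affine Hecke algebras, and Ciubotaru and He \cite{CH} allowed unequal parameters. He and Schremmer \cite{HS} recently proved it for Kac--Moody groups over finite fields.

Here we consider affine Kac--Moody groups over \emph{local} fields. The relevant Weyl group is $\tW=Y\rtimes W$, where $W$ is already an affine Weyl group and $Y$ is a lattice. It is not a Coxeter group. Its Hecke algebra $H=\bigoplus_{k\in\ZZ}H_k$ is graded by the level and has a central element $q$. The subalgebra $H_0$ is a double affine Hecke algebra \cite{Ch}. The $H_k$ with $k>0$ are the components of positive level in the Iwahori--Hecke algebra of a $p$-adic loop group \cite{BKP,BGR}.

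\subsection{} The literal analogue of the basis theorem is false, since $\bH$ can have torsion (\S\ref{torsion}). We show that the failure is confined to the roots of unity in $q$.

For $J$ a proper subset of the simple reflections, $H$ contains the affine Hecke algebra $H_J$ of $Y\rtimes W_J$. Call a conjugacy class $\co$ of $\tW$ \emph{admissible} if it contains an element of some $Y\rtimes W_J$ whose Newton point is dominant for $W$. Such a class has level $\ge 0$, and minimal length elements of $Y\rtimes W_J$ attach to it an element $T_\co\in\bH$. Let $\ca$ be the ring of Laurent polynomials over $\ZZ$ in the Hecke parameters, and put
\[R=\ca[q^{\pm1}][(1-q^n)^{-1};\ n\ge1].\]

\begin{thmA}
Over $R$, the cocenter of $H$ is the colimit of the cocenters of the $H_J$. For $k\ge0$, its part of level $k$ is free of finite rank. A basis is given by the $T_\co$, where $\co$ runs over representatives of the admissible classes of level $k$ modulo multiplication by $q$.
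\end{thmA}

An automorphism of $H$ exchanges the levels $k$ and $-k$. Theorem A survives any base change. For instance, over any field in which $q$ is not a root of unity, the dimension of the space of traces on a double affine Hecke algebra is independent of the Hecke parameters.

\subsection{} When $q$ is not a root of unity and positive levels are present, $H$ has no finite dimensional modules. Theorem A nevertheless allows us to define, for $|q|>1$, the character on $H_k$ ($k>0$) of a module induced from a simple $H_J$-module.

\begin{thmB}
Take complex coefficients and the equal parameters attached to a non-archimedean local field. Let $k>0$.

(1) An element of $\bH_k$ is killed by all these characters if and only if it is killed by a product of elements $1-q^n$.

(2) For all values of $q$ outside a discrete subset of $\{|q|>1\}$, every trace of level $k$ is a finite linear combination of these characters.
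\end{thmB}

For $k\ge2$, $\bH_k$ is also the part of level $k$ in the cocenter of the Iwahori--Hecke algebra of the loop group (Proposition \ref{loop}).

\subsection{} The closest earlier computations that we know are at level zero. They concern the undeformed algebras of rank one \cite{Ob,EOR}, and type $A$ in connection with skein modules \cite{GJV}. At positive level, Cherednik and Ma \cite{CM} studied coinvariants of the polynomial representation. The shape of our basis follows the Newton decomposition for reductive groups \cite{HN2,CH,He}.

Spanning is proved by applying \cite{HN} twice, to $W$ and to the groups $Y\rtimes W_J$. For linear independence there are not enough finite dimensional representations. We use instead a complex built on the Coxeter complex of $W$, compute its first homology when the Hecke parameters are $1$, and deform. The idea of assembling traces over such a complex is not new; see \cite{HiN,LNY}.

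We do not treat Kac--Moody data of indefinite type or extensions of $W$ by diagram automorphisms. We do not determine $\bH$ at roots of unity, and we do not know whether the exceptional set in Theorem B (2) is empty.

\section{Preliminary}

\subsection{}\label{affine} Fix an indecomposable generalized Cartan matrix of affine type, indexed by $S$. Let $(\fh,\a_s,\a_s^\vee)$ be its realization over $\RR$, with the usual rational form $\fh_\QQ$ and Weyl group $(W,S)$. Let $\d$ be the null root and $K$ the canonical central element. The \emph{level} of $\l\in\fh$ is $\d(\l)$. For $J\subset S$, we call $\l$ \emph{$J$-dominant} if $\a_s(\l)\ge0$ for $s\in J$, and \emph{dominant} if it is $S$-dominant. We use the following facts from \cite[Ch.~3 and 6]{Kac}.

(a) There is a rational $W$-invariant form on $\fh$ with $(K,\l)=\d(\l)$, such that $(\a_s^\vee,\cdot)$ is a positive multiple of $\a_s$. On $\ker\d=\sum_s\RR\a_s^\vee$ it is positive semidefinite with radical $\RR K$.

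(b) $W$ acts as an affine Weyl group on the Euclidean space $X=\d^{-1}(1)/\RR K$. Its translations $\tau_\b$ are indexed by a full rational lattice in $\ker\d/\RR K$, and they act on $\fh$ by
\[\tau_\b(\l)=\l+\d(\l)\b-\bigl((\l,\b)+\tfrac12(\b,\b)\d(\l)\bigr)K.\]

(c) A vector of positive level has a unique dominant conjugate $\nu$. The stabilizer of $\nu$ is generated by $J_\nu=\{s\in S;\a_s(\nu)=0\}\ne S$. A vector of level zero is dominant if and only if it lies in $\RR K$.

\subsection{} Let $Y\subset\fh_\QQ$ be a finitely generated subgroup with $\a_s^\vee\in Y$ and $\a_s(Y)\subset\ZZ$ for all $s$. Let $c\in\RR_{>0}K$ generate $Y\cap\RR K$. Put $\tW=Y\rtimes W$. We call $w$ the \emph{linear part} and $\d(\l)$ the \emph{level} of $t^\l w\in\tW$.

Let $\ca$ be the ring of Laurent polynomials over $\ZZ$ in $v_s,v_s'$ ($s\in S$), where we identify $v_s=v_s'$ if $\a_s(Y)=\ZZ$, and $v_s=v_{s'}$ if $ss'$ has order $3$. The algebra $H$ is free over $\ca$ with basis $\th_\l T_w$ ($\l\in Y$, $w\in W$). The $T_w$ span the Hecke algebra of $W$, with $(T_s-v_s)(T_s+v_s^{-1})=0$. Moreover $\th_\l\th_\mu=\th_{\l+\mu}$ and
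\[\th_\l T_s-T_s\th_{s\l}=\bigl(v_s-v_s^{-1}+(v_s'-v_s'^{-1})\th_{-\a_s^\vee}\bigr)\frac{\th_\l-\th_{s\l}}{1-\th_{-2\a_s^\vee}}.\]
See \cite[\S6]{BGR}. If $\d(Y)=0$, then $H$ is a double affine Hecke algebra.

Both $H$ and $\bH$ are graded by the level. The element $q=\th_c$ is central. We also write $q$ for $t^c\in\tW$. For an $\ca[q^{\pm1}]$-module $M$, let $M_R$ be its localization. The assignment $\th_\l\mapsto\th_{-\l}$, $T_s\mapsto-T_s^{-1}$ respects the relations. It defines an automorphism which inverts $q$ and changes the sign of the level.

\subsection{}\label{torsion} The following example explains why we localize. Take type $A_2^{(1)}$, so that there is one parameter $v$. The vector $\mu=\a_1^\vee-\a_2^\vee$ is fixed by $w=s_1s_2s_1s_0$. Moving $\th_\mu$ through $T_w$ gives $[\th_\mu,T_w]=(v-v^{-1})h$. The map $H\to\ZZ[W]$ which sends $v$ and all $\th_\l$ to $1$ takes $h$ to $3(s_2s_1s_0-s_1s_2s_0)$. These two Coxeter elements are glide reflections whose glide vectors lie in different orbits of the finite Weyl group, so they are not conjugate. Thus $h$ is a nonzero torsion element of $\bH$.

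\subsection{} From now on $I,J$ denote proper subsets of $S$. Let $\Phi_J$ be the finite root system of $J$ and $\fh_J$ the span of its coroots. Put $\tW_J=Y\rtimes W_J$, and let $H_J$ be the span of the $\th_\l T_w$ with $w\in W_J$.

The group $\tW_J$ acts on $\fh=\fh_J\oplus\fh_J^\perp$ by affine maps. The hyperplanes $\a=n$ ($\a\in\Phi_J$, $n\in\ZZ$) are the \emph{$J$-walls}. They cut $\fh$ into \emph{$J$-alcoves}, one of which is $\D_J=\{0<\a<1\text{ for }\a\in\Phi_J^+\}$. The length $\ell_J(x)$ is the number of $J$-walls separating $\D_J$ and $x\D_J$. By \cite[\S3]{Lu}, $H_J$ is an affine Hecke algebra of $\tW_J$. Its Iwahori--Matsumoto basis $(T^J_x)$ satisfies $T^J_w=T_w$ for $w\in W_J$, and $T^J_{t^\l}=\th_\l$ for $J$-dominant $\l$.

If $x=t^\l w$ and $w^m=1$, the \emph{Newton point} of $x$ is $\nu_x=\frac1m\sum_{i=1}^mw^i\l$. For $x\in\tW_J$, let $[x]_J$ be its conjugacy class in $\tW_J$, and let
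\[V_x=\{p\in\fh;\ xp=p+\nu_x\}.\]
This is a nonempty $x$-stable affine subspace. A point $p\in V_x$ is \emph{$J$-regular} if every $J$-wall through $p$ contains $V_x$. For a $J$-alcove $A$, let $n_x(A)$ be the number of $J$-walls which contain $V_x$ and separate $A$ from $xA$.

We write $x\to x'$ if $x'$ is reached from $x$ by conjugations by affine simple reflections, none of which increases the length.

\begin{thm}\label{HN}
Let $x\in\tW_J$.

(1) We have $x\to x'$ for some $x'$ of minimal length in $[x]_J$. The image of $T^J_{x'}$ in $\bH_J$ is the same for all minimal length elements $x'$ of $[x]_J$. We denote it by $T[x]_J$.

(2) Let $A=y\D_J$, $y\in\tW_J$, be an alcove whose closure contains a $J$-regular point $p$ of $V_x$. Let $L$ be the set of affine simple reflections fixing $y^{-1}p$, and $W_L$ the finite group they generate. Then $y^{-1}xy=ux_0$, where $u\in W_L$, $x_0$ is minimal in $W_Lx_0$ and normalizes $L$, and
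\[\ell_J(u)=n_x(A),\qquad \ell_J(x_0)=\sum_{\a\in\Phi_J^+}|\a(\nu_x)|.\]
The element $y^{-1}xy$ has minimal length in $[x]_J$ if and only if $n_x(A)$ is the minimum of $n_x$. Alcoves $A$ with this property exist.

(3) The elements $T[x]_J$, one for each class, form an $\ca$-basis of $\bH_J$.
\end{thm}

Parts (1) and (2) are \cite[Proposition 2.8, Theorem 2.10 and its proof, Corollary 5.2]{HN}, applied to the action on $\fh_J$. In (3), spanning follows from (1). Independence is \cite[Theorem 6.7]{HN} for equal parameters and follows from \cite[Theorem 8.1]{CH} in general. We also need a statement about $W$ itself \cite[Corollary 2.9, Theorem 2.10]{HN}:

(a) If $w\in W$ has finite order, then $w\to w'$ for some $w'$ in some $W_J$.

\section{Minimal length elements and Levi subalgebras}

In this section $I\subset J\subsetneq S$. We describe the map $\bH_I\to\bH_J$ in the bases of Theorem \ref{HN}. The first lemma is well known; compare \cite{BK}.

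\begin{lem}\label{positive}
Let $x=t^\l w\in\tW_I$, with $\a(\l)\ge0$ for all $\a\in\Phi_J^+-\Phi_I$. Then $T^I_x=T^J_x$.
\end{lem}

\begin{proof}
The hypothesis depends only on $W_IxW_I$. This double coset contains $t^\mu$ with $\mu$ $I$-dominant, hence $J$-dominant, and $T^I_{t^\mu}=\th_\mu=T^J_{t^\mu}$. Let $s\in I$ and $x'\in\tW_I$. Since $\D_J\subset\D_I$, we have $\ell_I(sx')>\ell_I(x')$ if and only if $\ell_J(sx')>\ell_J(x')$. The same holds for $x's$. So multiplication of $x'$ by $s$ on either side multiplies $T^I_{x'}$ and $T^J_{x'}$ by the same element $T_s^{\pm1}$. The equality therefore spreads over the double coset.
\end{proof}

\begin{lem}\label{hull}
Let $p$ lie in the closure of $\D_J$, and let $W_L$ be generated by the reflections in the $J$-walls through $p$. For $x\in\tW_J$ put $P(x)=\conv(W_J(xp-p))$.

(1) If $x'\le x$ in the Bruhat order, then $P(x')\subset P(x)$. If also $x'\notin W_LxW_L$, then $P(x')$ does not meet $W_J(xp-p)$.

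(2) In $\bH_J$, the element $T^J_x$ is a linear combination of elements $T[x']_J$ with $\nu_{x'}\in P(x)$.
\end{lem}

\begin{proof}
(1) It is enough to treat $x'=rx$, where $r$ is the reflection in a wall $a=\a+n=0$ with $a(p)\le0\le a(xp)$. Put $\eta=xp-p$. Then $x'p-p=\eta-a(xp)\a^\vee$ lies on the segment from $\eta$ to $s_\a\eta=\eta-(a(xp)-a(p))\a^\vee$. This gives the inclusion. If it is an endpoint, then $a(p)=0$ or $a(xp)=0$, so $x'\in W_LxW_L$. Otherwise every $\eta'\in P(x')$ has $(\eta',\eta')<(\eta,\eta)$, as the form is positive definite on $\fh_J$.

(2) Let $\Sigma(x)$ be the set of classes which contain an element $\le x$. Let $s$ be an affine simple reflection. Suppose that $sxs\neq x$ has the same length as $x$. Then the two elements are $sm$ and $ms$ for some shorter $m$. They have the same $\Sigma$, by the subword property, and give the same element of $\bH_J$. If $sxs$ is shorter than $x$, then in $\bH_J$ the element $T^J_x$ is a combination of $T^J_{sx}$ and $T^J_{sxs}$, and $sx,sxs\le x$. By Theorem \ref{HN} (1) and induction on the length, only classes in $\Sigma(x)$ occur in $T^J_x$.

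Finally, $\nu_{x'}$ is an average of vectors $x'^{\,i+1}p-x'^{\,i}p$, which lie in $W_J(x'p-p)$. Hence $\nu_{x'}\in P(x')\subset P(x)$ for $x'\le x$.
\end{proof}

The last assertion of the next result is in substance due to He and Nie \cite{HN2}.

\begin{prop}\label{levi}
Let $x\in\tW_I$. In $\bH_J$, the difference $T[x]_I-T[x]_J$ is a linear combination of elements $T[x']_J$ with
\[\nu_{x'}\in\conv(W_J\nu_x),\qquad\nu_{x'}\notin W_J\nu_x.\]
It is zero if $\a(\nu_x)\ge0$ for all $\a\in\Phi_J^+-\Phi_I$.
\end{prop}

\begin{proof}
The statement depends only on $[x]_I$. So we may assume that $x$ has minimal length in $[x]_I$ and that the closure of $\D_I$ contains an $I$-regular point of $V_x$. It then contains an open subset of $V_x$, and hence a $J$-regular point $p$.

Choose $z\in Y$ on which $\Phi_I$ vanishes and $\Phi_J^+-\Phi_I$ is positive. Since $V_x+\RR z=V_x$, every $J$-wall containing $V_x$ is an $I$-wall. Let $A=y\D_J\subset\D_I$ be a $J$-alcove with $p$ in its closure. By Theorem \ref{HN} (2), applied to $I$ and to $J$, the element $y^{-1}xy=ux_0$ has minimal length in $[x]_J$.

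For $g,g'\in\tW_J$ and $N$ large, put
\[\Theta(g,g')=(T^J_{t^{Nz}g})^{-1}\,T^J_{t^{Nz}g'}.\]
A reduced expression $g^{-1}g'=s_1\cdots s_l\omega$, with $\ell_J(\omega)=0$, gives a minimal gallery from $g\D_J$ to $g'\D_J$. We have
\[\Theta(g,g')=(T^J_{s_1})^{\epsilon_1}\cdots(T^J_{s_l})^{\epsilon_l}T^J_\omega,\qquad\epsilon_i=\pm1,\]
where $\epsilon_i=1$ exactly when the $i$th step moves away from $t^{-Nz}\D_J$. For a step across an $I$-wall, this means that it moves away from $\D_I$. For a step across a wall $\a=n$ with $\a\in\Phi_J^+-\Phi_I$, it means that $\a$ increases.

As $\ell_I(t^{Nz})=0$, Lemma \ref{positive} gives $T^I_x=\Theta(1,x)$. A minimal gallery from $\D_J$ to $A$ crosses no $I$-wall, and $x$ permutes the other walls preserving their orientations. Hence $\Theta(x,xy)=\Theta(1,y)$, and
\[T^I_x=\Theta(1,y)\,\Theta(y,xy)\,\Theta(1,y)^{-1}.\]

Compute $\Theta(y,xy)$ from a reduced expression of $u$ followed by one of $x_0$. The gallery starts inside $\D_I$, so every step across an $I$-wall has sign $+$. This includes all steps coming from $u$. Any other wall $\a=n$ ($\a>0$) which is crossed contains neither $p$ nor $p+\nu_x$. It thus separates these points, and the step has the sign of $\a(\nu_x)$. If all signs are $+$, then $\Theta(y,xy)=T^J_{ux_0}$, which proves the last assertion.

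In general, $\Theta(y,xy)-T^J_{ux_0}$ is a combination of elements $T^J_{u'x_1}$ with $u'\le u$ and $x_1<x_0$. We have $u'x_1\le ux_0$, and $u'x_1$ is not in $W_Lux_0W_L=W_Lx_0$. Now apply Lemma \ref{hull} at the point $y^{-1}p$.
\end{proof}

\section{Admissible conjugacy classes}

\subsection{}\label{facets} Let $C$ be the colimit of the $\bH_J$. This is the quotient of $\bigoplus_{J\subsetneq S}\bH_J$ in which each element of $\bH_I$ is identified with its image in $\bH_J$ for $I\subset J$. There is a natural map $C\to\bH$.

Let $\tW$ act on $X$ through $W$. The face $F_J$ of the fundamental simplex has stabilizer $\tW_J$. For $x\in\tW$, the fixed set $X^x$ is empty if the linear part of $x$ has infinite order. Otherwise it is an affine subspace and a union of facets. To a facet $gF_J\subset X^x$ we attach the pair $(J,[g^{-1}xg]_J)$. Write $Z(x)$ for the centralizer of $x$ in $\tW$. The following is immediate from the definitions.

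(a) This is a bijection from the $Z(x)$-orbits of facets in $X^x$ to the pairs $(J,[x']_J)$ with $x'$ conjugate to $x$ in $\tW$. Passing to a face corresponds to passing from $(I,[x']_I)$ to $(J,[x']_J)$ with $I\subset J$. As $X^x$ is connected, any two of these pairs are linked by such moves and their inverses.

\subsection{}\label{adm} Let $\co$ be admissible. Choose $J$ and $x\in\co\cap\tW_J$ with $\nu_x$ dominant. By \S\ref{affine} (c), $\nu_\co=\nu_x$ depends only on $\co$. Put
\[T_\co=T[x]_J\in C,\]
and use the same symbol for its image in $\bH$.

This does not depend on the choices. At level zero, all elements of $\co$ have Newton point $\nu_\co\in\RR K$, and we use \S\ref{facets} (a) and Proposition \ref{levi}. At positive level put $\nu=\nu_\co$. The linear part of $x$ fixes $\nu$, so $x\in\tW_{J\cap J_\nu}$, and $T[x]_J=T[x]_{J\cap J_\nu}=T[x]_{J_\nu}$ by Proposition \ref{levi}. Any two elements of $\co$ with Newton point $\nu$ are conjugate in $\tW_{J_\nu}$.

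We have $qT_\co=T_{q\co}$ and $\nu_{q\co}=\nu_\co+c$. So $q^\ZZ$ acts freely on the admissible classes. It has finitely many orbits at each level. Indeed, Newton points have bounded denominators, so there are finitely many dominant ones of a given level modulo $\ZZ c$. There are finitely many $w\in\bigcup_JW_J$. For given $w$ and $\nu$, the $\l$ with $\nu_{t^\l w}=\nu$ form finitely many cosets of $(1-w)Y$.

\begin{lem}\label{periodic}
(1) If $w\in W$ has infinite order, then $w\mu=\mu+nc$ for some $\mu\in Y$ and $n\ne0$.

(2) If a class $\co$ of level $\ge0$ is not admissible, then $q^n\co=\co$ for some $n\ne0$.
\end{lem}

\begin{proof}
(1) Write $w^m=\tau_\b$ with $m>0$ and $\b\ne0$. Choose $\mu$ in the coroot lattice which is a nonzero multiple of $\b$ modulo $\RR K$. Since $w$ fixes $\b$, we have $w\mu=\mu+nc$ for some integer $n$. Then $mnc=-(\mu,\b)K\ne0$.

(2) Let $x=t^\l w\in\co$. If $w$ has infinite order, then $t^{-\mu}xt^\mu=q^nx$ with $\mu$ as in (1). Otherwise $w$ lies in a conjugate of some $W_J$, and \S\ref{affine} (c) shows that $x$ has level zero and $\nu_x\notin\RR K$. Choose a translation $\tau_\b$ with $\b$ a nonzero multiple of $\nu_x$ modulo $\RR K$. It commutes with $w$, and $\tau_\b\l-\l=-(\l,\b)K=-(\nu_x,\b)K$ is a nonzero multiple of $c$. So $\tau_\b x\tau_\b^{-1}=q^nx$ with $n\ne0$.
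\end{proof}

\begin{prop}\label{onto}
The map $C_R\to\bH_R$ is surjective.
\end{prop}

\begin{proof}
Call $w\in W$ good if all $\th_\l T_w$ lie in the image. Assume that all elements shorter than $w$ are good, and write $\equiv$ for congruence modulo commutators and the terms $\th_\mu T_{w'}$ with $\ell(w')<\ell(w)$.

If $w$ has infinite order, take $\mu$ as in Lemma \ref{periodic} (1). Then
\[0\equiv[\th_\mu,\th_{\l-\mu}T_w]\equiv(1-q^n)\th_\l T_w,\]
and $w$ is good.

If $w$ has finite order, then $w\to w'$ with $w'$ in some $W_J$, and $w'$ is good. It is enough to show that $w$ is good if $sws\ne w$ is good and $\ell(sws)\le\ell(w)$. In this situation $sw<w$ or $ws<w$. In the first case $\th_\l T_w\equiv T_s\th_{s\l}T_{sw}\equiv\th_{s\l}T_{sw}T_s$. In the second case $\th_\l T_w\equiv T_s\th_\l T_{ws}\equiv\th_{s\l}T_sT_{ws}$. Either way the result is $\th_{s\l}T_{sws}$ if $\ell(sws)=\ell(w)$, and is $\equiv0$ otherwise.
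\end{proof}

\begin{prop}\label{span}
For $k\ge0$, the $T_\co$ with $\co$ admissible of level $k$ span the part of level $k$ of $C_R$.
\end{prop}

\begin{proof}
By Theorem \ref{HN} (3), we must show that each $T[x]_I$ of level $k$ lies in their span.

Let $k=0$. The numbers $(\nu_x,\nu_x)$ are nonnegative rationals with bounded denominators, and we use induction on them. If $\nu_x\in\RR K$, then $T[x]_I$ is some $T_\co$. Otherwise $x$ is conjugate to $q^nx$ with $n\ne0$. By \S\ref{facets} (a) and Proposition \ref{levi},
\[(1-q^n)T[x]_I=T[x]_I-T[q^nx]_I\]
is a combination of elements $T[x']_J$ with $(\nu_{x'},\nu_{x'})<(\nu_x,\nu_x)$. This finishes the case $k=0$.

Let $k>0$. Fix $e\in\fh$ of level $k$ with $\a_s(e)>0$ for all $s$. The function $f(\nu)=(\nu-e,\nu-e)$ is convex on $\d^{-1}(k)$. On Newton points it takes finitely many values below any bound. We may assume that $\nu=\nu_x$ is $I$-dominant, and we use induction on $f(\nu)$.

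Put $J=\{s\in S;\a_s(\nu)\le0\}$. This is a proper subset because $k>0$. We have $x\in\tW_{I\cap J}$ and, by Proposition \ref{levi}, $T[x]_I=T[x]_{I\cap J}$. If $\nu$ is dominant, this is some $T_\co$. If not, the same proposition writes it as a combination of elements $T[x']_J$ with $\nu_{x'}\in\conv(W_J\nu)$. We may take $\nu_{x'}$ to be $J$-dominant, so that $\nu_{x'}\ne\nu$. For $w\in W_J$, the vector $w\nu-\nu$ is a nonnegative combination of simple coroots. Hence $f(w\nu)-f(\nu)=-2(w\nu-\nu,e)$ is negative unless $w\nu=\nu$. By convexity $f(\nu_{x'})<f(\nu)$, and the induction applies.
\end{proof}

\section{Cocenter of $H$}

\subsection{} Let $\fm\subset\ca\otimes\QQ$ be the ideal generated by all $v_s-1$ and $v'_s-1$. Fix $n\ge1$ and put $\Lambda=(\ca\otimes\QQ)/\fm^n$. A subscript $\Lambda$ denotes base change from $\ca$. In this section, \emph{torsion} means torsion over $\QQ[q^{\pm1}]$.

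\begin{lem}\label{deform}
Let $D'\subset D$ be chain complexes of $\Lambda[q^{\pm1}]$-modules such that $E=D/D'$ is free over $\Lambda$. If the first homology of $E/\fm E$ is torsion, then so is the kernel of $\mathrm H_0(D')\to\mathrm H_0(D)$.
\end{lem}

\begin{proof}
The finite filtration $\fm^iE$ has quotients $(\fm^i/\fm^{i+1})\otimes_\QQ E/\fm E$. So $\mathrm H_1(E)$ is torsion, and it maps onto the kernel.
\end{proof}

Suppose we are given modules $M_J$ ($J\subsetneq S$) with compatible maps $M_I\to M_J$ for $I\subset J$. Let $\mathcal S(M_J)$ be the chain complex of the fundamental simplex with coefficients $M_J$ on the face $F_J$. Its homology in degree zero is the colimit of the $M_J$. If the $M_J$ are complexes, we take the total complex.

The group $\tW$ is polycyclic-by-finite. Hence all its subgroups are finitely generated and have finite dimensional first rational homology.

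\begin{prop}\label{kernel}
The kernel of $C_\Lambda\to\bH_\Lambda$ is torsion.
\end{prop}

\begin{proof}
Let $B(H_J,M)$ denote the Hochschild chain complex over $\Lambda$ of $H_{J,\Lambda}$ with coefficients in $M_\Lambda$, with $q$ acting through $M$. Put
\[D'=\mathcal S(B(H_J,H_J))\ \subset\ D=\mathcal S(B(H_J,H)).\]
Then $\mathrm H_0(D')=C_\Lambda$. Since the $H_J$ generate $H$, we have $\sum_J[H_J,H]=[H,H]$, and so $\mathrm H_0(D)=\bH_\Lambda$. The quotient $E=D/D'$ is free over $\Lambda$.

Modulo $\fm$ the algebra is $\QQ[\tW]$, and $B(H_J,H)$ is the standard complex for the homology of $\tW_J$ acting on $\QQ[\tW]$ by conjugation. The fundamental simplex is a strict fundamental domain for $\tW$ on $X$, with stabilizers $\tW_J$. So $D/\fm D$ computes the $\tW$-equivariant homology of $X\times\tW$, where $\tW$ acts on itself by conjugation. Likewise $D'/\fm D'$ computes that of $\{(p,x);xp=p\}$. Therefore
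\[\mathrm H_1(E/\fm E)=\bigoplus_x\mathrm H_1^{Z(x)}(X,X^x;\QQ),\]
where $x$ runs over representatives of the conjugacy classes of $\tW$. The element $q$ permutes the summands as it permutes the classes.

If the linear part of $x$ has finite order, then $X$ and $X^x$ are contractible and the summand vanishes. Otherwise it is the finite dimensional space $\mathrm H_1(Z(x),\QQ)$, and the class of $x$ has a finite $q$-orbit by Lemma \ref{periodic} (1). So the sum is torsion, and Lemma \ref{deform} applies.
\end{proof}

\begin{prop}\label{indep}
The elements $T_\co$, for all admissible classes $\co$, are linearly independent over $\Lambda$ in $C_\Lambda$.
\end{prop}

\begin{proof}
Fix $k\ge0$, and let $D$ be the part of level $k$ of $\mathcal S(\bH_{J,\Lambda})$. By Theorem \ref{HN} (3) it is free over $\Lambda$ on the elements $T[x]_J$. By \S\ref{facets} (a), $D/\fm D$ is the direct sum of the rational cellular chain complexes of the spaces $X^x/Z(x)$. Here $x$ runs over the classes of level $k$ whose linear part has finite order. No signs intervene, because $W$ preserves the types of vertices. The image $\bar Z(x)$ of $Z(x)$ in $W$ acts properly on the contractible space $X^x$. So the homology of the summand of $x$ is $\mathrm H_*(\bar Z(x),\QQ)$.

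We construct a subcomplex $D'$ which satisfies the hypotheses of Lemma \ref{deform} and has $\mathrm H_0(D')=\bigoplus_\co\Lambda T_\co$, the sum being over the admissible classes of level $k$.

Let $k>0$. All classes in question are admissible, and $\bar Z(x)$ is finite because it fixes $\nu_x$. For each $\co$ choose a basis element $T[x]_J$ which represents $T_\co$ and has $|J|=|S|-1$. Let $D'$ be their span, in degree zero. Then $D'\to D$ is a quasi-isomorphism modulo $\fm$.

Let $k=0$. Let $D'$ be spanned by the $T[x]_J$ with $\nu_x\in\RR K$. By Proposition \ref{levi}, the maps $\bH_I\to\bH_J$ send $T[x]_I$ to $T[x]_J$ for such $x$. So $D'$ is a subcomplex, and $\mathrm H_0(D')$ is as required by \S\ref{facets} (a). Modulo $\fm$, the quotient $D/D'$ is the sum of the summands of the non-admissible classes. Each has finite dimensional first homology, and $q$ permutes them with finite orbits by Lemma \ref{periodic} (2). So this first homology is torsion.

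In both cases the kernel of $\bigoplus_\co\Lambda T_\co\to C_\Lambda$ is torsion. But $q^\ZZ$ permutes the $\co$ freely, so the source is torsion free.
\end{proof}

We can now prove Theorem A.

\begin{thm}\label{main}
The map $C_R\to\bH_R$ is an isomorphism. For $k\ge0$, let $\co_1,\dots,\co_m$ represent the $q^\ZZ$-orbits of admissible classes of level $k$. Then $T_{\co_1},\dots,T_{\co_m}$ is an $R$-basis of $(\bH_k)_R$.
\end{thm}

\begin{proof}
By Proposition \ref{indep}, the $T_\co$ span a torsion free submodule of $C_\Lambda$. By Proposition \ref{kernel} they remain independent over $\Lambda$ in $\bH_\Lambda$.

Take a relation among the $T_{\co_j}$ in $\bH_R$. After multiplication by a product of elements $1-q^i$, it becomes a relation $\sum_\co a_\co T_\co=0$ in $\bH$ with $a_\co\in\ca$. Then $a_\co\in\fm^n$ for all $n$, so $a_\co=0$. Together with Propositions \ref{onto} and \ref{span}, this proves both assertions at levels $k\ge0$. The automorphism which changes the sign of the level preserves each $H_J$ and the localization. This gives the first assertion at negative levels.
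\end{proof}

In particular, every $h\in H_k$ has uniquely determined class coefficients $f_{h,j}\in R$ with $h=\sum_jf_{h,j}T_{\co_j}$ in $\bH_R$.

\begin{cor}
Suppose that $\d(Y)=0$. Specialize $H$ to an algebraically closed field of any characteristic, with arbitrary nonzero Hecke parameters and with $q$ nonzero and not a root of unity. Then the space of traces has dimension $m$, the number of admissible classes modulo $q$. There are at most $m$ isomorphism classes of finite dimensional simple modules.
\end{cor}

\begin{proof}
The cocenter commutes with base change, and the characters of non-isomorphic finite dimensional simple modules are linearly independent.
\end{proof}

\subsection{} Consider type $A_1^{(1)}$. For $Y=\ZZ\a_0^\vee+\ZZ\a_1^\vee$ we get the double affine Hecke algebra of type $C^\vee C_1$. Modulo $q$, the linear parts $1,s_0,s_1$ contribute $1,2,2$ admissible classes, so the rank is $5$. For the loop group of $SL_2$ we add to $Y$ a vector $d$ with $\a_0(d)=1$ and $\a_1(d)=0$. At level $k>0$ the contributions are $\lfloor k/2\rfloor+1,\,1,\,2$, so the rank is $\lfloor k/2\rfloor+4$.

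\section{Characters of $p$-adic loop groups}

\subsection{} In this section $\d(Y)\ne0$. We specialize to $\CC$ by $v_s=v'_s=r^{1/2}$, where $r$ is a prime power. The element $q$ is not specialized.

Let $H^+\subset H$ be spanned by the $\th_\l T_w$ with $\d(\l)>0$ or $\l\in\ZZ c$. For the root datum of a loop group over a local field with $r$ residue classes, we have $\d(Y)=\ZZ$, and $H^+$ is the Iwahori--Hecke algebra \cite{BKP,BGR}.

\begin{prop}\label{loop}
If $\d(Y)=\ZZ$, then the cocenters of $H^+$ and $H$ agree at each level $k\ge2$.
\end{prop}

\begin{proof}
Let $d\in Y$ have level $1$. Since $H_0$ and $\th_{\pm d}$ generate $H$, it is enough to show that their commutators of level $k$ with elements of $H$ lie in $[H_1,H_{k-1}]$. This is clear for $\th_d$. Next, $[\th_{-d},h]=-[\th_d,\th_{-d}h\th_{-d}]$. Finally $H_k=\th_dH_{k-1}$, and $[a,\th_db]=[a\th_d,b]+[ba,\th_d]$ for $a\in H_0$ and $b\in H_{k-1}$.
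\end{proof}

At level $1$ we only assert that $\bH_1$ is a quotient of the cocenter of $H^+$.

\subsection{}\label{char} Fix $k>0$. Let $V$ be a simple $H_J$-module. It is finite dimensional, and $q$ acts on it by a scalar $q_0$. Assume that $|q_0|>1$, and put $M(V)=H\otimes_{H_J}V$. We define the character of $M(V)$ on $\bH_k$.

Let $I\subsetneq S$. List the minimal representatives $u$ of $W_I\backslash W/W_J$ by increasing length. This gives an exhaustive filtration of $M(V)$ by finite dimensional $H_I$-submodules. The subquotient $M_u$ is spanned by the $T_w\otimes V$ with $w\in W_IuW_J$ minimal in $wW_J$. Its weights, as characters of $Y$, are the $\chi\circ w^{-1}$ with $\chi$ a weight of $V$. For $h\in H_I$ of level $k$, put
\[\tr(h,M(V))=\sum_u\tr(h,M_u).\]

To see that this converges, view $H_I$ as a free right $\CC[Y]$-module. The matrix of left multiplication by $h$ involves a finite set $F\subset Y$ of exponents, all of level $k$. If $\chi$ is a weight of a simple $H_I$-module $N$, then $N$ is a quotient of $H_I\otimes_{\CC[Y]}\chi$. So the eigenvalues of $h$ on $N$ are bounded by $b_h\sum_{\l\in F}|\chi(\l)|$, with $b_h$ depending only on $h$. Hence
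\[|\tr(h,N)|\le b_h\sum_\chi\sum_{\l\in F}|\chi(\l)|,\]
where $\chi$ runs over the weights of $N$ with multiplicity. By \S\ref{affine} (b), the series $\sum_{w\in W}|\chi(w\l)|$ converges when $\d(\l)>0$ and $|\chi(c)|>1$.

Thus $\tr(h,M(V))$ is the absolutely convergent sum of the traces of $h$ on the composition factors of $M(V)$ over $H_I$. It follows that these forms are compatible with inclusions $I\subset I'$, and define a linear form on the part of level $k$ of $C$. By Theorem \ref{main}, it comes from a unique linear form on
\[\bH_k(q_0)=\bH_k/(q-q_0)\bH_k.\]
This is the \emph{character} of $M(V)$.

\subsection{} Let $z\in\fh^*\otimes\CC$ vanish on $\fh_J$. Twisting by the automorphism $\th_\l T_w\mapsto e^{z(\l)}\th_\l T_w$ of $H_J$ turns a module $V$ into a module $V_z$. We now take $V$ simple with $q$ acting by $1$, so that $q$ acts on $V_z$ by $e^{z(c)}$.

\begin{lem}\label{expansion}
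Let $\co$ be admissible of level $k$, and put $\nu=\nu_\co$ and $I=J_\nu$. There are constants $a_{\co,u}(V)$ such that, for $\operatorname{Re}z(c)>0$,
\[\tr(T_\co,M(V_z))=\sum_{u\in W_I\backslash W/W_J}a_{\co,u}(V)\,e^{z(u^{-1}\nu)}.\]
The series converges absolutely. If $I=J$, then $a_{\co,1}(V)=\tr(T_\co,V)$, with $T_\co$ viewed in $\bH_J$.
\end{lem}

\begin{proof}
The roots of $\Phi_I$ vanish on $\nu$. By Theorem \ref{HN} (2), we can represent $T_\co$ by $T^I_x$ with $x\in W_Lx_0$, where $x_0$ has length zero and normalizes $L$. Since $W_L$ is finite, $x_0^n=x^n=t^{n\nu}$ for some $n>0$. Then $(T^I_x)^n=h\th_{n\nu}$, where $h$ lies in the finite dimensional Hecke algebra of $W_L$ and $\th_{n\nu}$ is central in $H_I$.

On the subquotient $M_u$ of $M(V_z)$, the eigenvalues of $\th_{n\nu}$ are constants times $e^{nz(u^{-1}\nu)}$. So the eigenvalues of $e^{-z(u^{-1}\nu)}T^I_x$ on $M_u$ lie in a finite set independent of $z$. Its trace is continuous in $z$, and hence constant. This constant is $a_{\co,u}(V)$. If $I=J$, then $M_1=V_z$.
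\end{proof}

We also use the density theorem for $H_J$: the characters of simple modules separate $\bH_J$. See \cite{Kaz,Fl}, as quoted in \cite[\S6]{HN}. The following is Theorem B.

\begin{thm}
Let $k>0$.

(1) An element of $\bH_k$ is killed by the characters of all $M(V)$ if and only if its image in $\bH_k[(1-q^n)^{-1};n\ge1]$ is zero.

(2) For $q_0$ outside a discrete subset of $\{|q_0|>1\}$, the characters of the $M(V)$ on which $q$ acts by $q_0$ span the dual of $\bH_k(q_0)$.
\end{thm}

\begin{proof}
We begin with (2). Let $\co_1,\dots,\co_m$ be as in Theorem \ref{main}. There is a unique $r_j\in\RR$ such that $\nu_j=\nu_{\co_j}+r_jc$ satisfies $(\nu_j,\nu_j)=0$. We choose the representatives so that $0\le r_j<1$. Write $q_0=e^t$ with $\operatorname{Re}t>0$. The elements $E_j=e^{r_jt}T_{\co_j}$ form a basis of $\bH_k(q_0)$.

Fix $i$, and put $J=J_{\nu_i}$ and $B=\{j;\nu_j=\nu_i\}$. We first show that

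(a) the functions $V\mapsto\tr(T_{\co_j},V)$, $j\in B$, are linearly independent on the simple $H_J$-modules on which $q$ acts by $1$.

Choose $\zeta\in\fh^*$ which vanishes on $\fh_J$ and on $\nu_i$ and has $\zeta(c)=1$. For the grading of $H_J$ by $\fh/\fh_J$, the element $T_{\co_j}$ has degree $\nu_i-r_jc$. So twisting $V$ by $\sigma\zeta$, $\sigma\in\CC$, multiplies $\tr(T_{\co_j},V)$ by $e^{-r_j\sigma}$. Taking $\sigma\in2\pi\sqrt{-1}\,\ZZ$, we see that a linear relation splits according to the value of $r_j$. Taking arbitrary $\sigma$, we see that each piece holds on all simple $H_J$-modules. By density and Theorem \ref{HN} (3), it is trivial. This proves (a).

Let $V$ be a module as in (a), and let $z$ vanish on $\fh_J$, with $z(c)=t$. By Lemma \ref{expansion},
\[e^{-z(\nu_i)}\tr(E_j,M(V_z))=\sum_ua_{\co_j,u}(V)\,e^{z(u^{-1}\nu_j-\nu_i)}.\]
Take the mean value as $z$ is translated by the purely imaginary forms which vanish on $\fh_J+\RR c$. The convergence is uniform under these translations. So the terms which remain are those with
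\[u^{-1}\nu_j=\nu_i+\eta-b\,c,\qquad\eta\in\fh_J,\quad b\in\RR.\]
We obtain a linear form $\varphi_{i,V}$ on $\bH_k(q_0)$ with
\[\varphi_{i,V}(E_j)=\sum_u a_{\co_j,u}(V)e^{-bt},\]
the sum being over these terms. It is a limit of linear combinations of characters. As $\bH_k(q_0)$ is finite dimensional, it lies in their span.

Both $\nu_i$ and $\nu_j$ are isotropic, and $\eta$ is orthogonal to $\nu_i$ and to $c$. Hence $(\eta,\eta)=2b\,(c,\nu_i)$, with $(c,\nu_i)>0$. So $b\ge0$, with equality only if $u^{-1}\nu_j=\nu_i$. By \S\ref{affine} (c), this means that $j\in B$ and $u=1$. Thus $\varphi_{i,V}(E_j)$ is holomorphic in $t$. As $\operatorname{Re}t\to\infty$, it tends to $\tr(T_{\co_j},V)$ if $j\in B$, and to $0$ otherwise.

By (a), we can choose $m$ of the forms $\varphi_{i,V}$ so that the limit of their matrix on $E_1,\dots,E_m$ is block diagonal and invertible. The determinant is then a nonzero holomorphic function on $\operatorname{Re}t>0$. The set of $t$ for which the characters do not span is contained in its zero set and is stable under $2\pi\sqrt{-1}\,\ZZ$. This proves (2).

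For (1), write the image of $h\in\bH_k$ in the localization as $\sum_jf_j(q)T_{\co_j}$. Every character factors through the localization. If all characters kill $h$, then by (2) the rational functions $f_j$ have infinitely many zeros, and so they vanish.
\end{proof}

\end{document}
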